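\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\zd}{\mathbb Z^d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\td}{\operatorname{td}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\LIM}{\operatorname*{LIM}}

\begin{document}\frenchspacing

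\title{Factor rigidity in every entropy rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all measurable factors of a mixing zero-entropy algebraic
$\zd$-action of pure entropy rank, on an arbitrary compact abelian
group. Each is the quotient of an algebraic factor by a compact group
of affine maps, and conjugacies between these factors are induced by
affine maps. Mixing can be weakened to a condition on ranks. This
removes every hypothesis on the target from the isomorphism rigidity
theorem of Einsiedler and Ward, and extends the classification of
factors of solenoids by Einsiedler and Lindenstrauss to every entropy
rank. The proofs use entropy along real subspaces and a comparison of
scales.
\end{abstract}

\maketitle

\section{Introduction}

By an {\bf algebraic $\zd$-action} $\mathsf X=(X,\alpha)$ we mean an
action of $\zd$ by continuous automorphisms of a compact metrizable
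abelian group $X$, equipped with its Haar measure $\lambda_X$. For
$d>1$, measurable maps between such systems of zero entropy are often
forced to be affine. This was shown for tori by Katok, Katok and
Schmidt~\cite{KKS}, and for classes of zero-dimensional groups
in~\cite{BS}, \cite{E} and~\cite{KS}. Einsiedler and Ward~\cite{EW}
proved it for a class $ET$ of $\ZZ^3$-actions of entropy rank two on
infinite-dimensional groups. Bhattacharya~\cite{B} went further: he
proved it whenever all sub-actions of rank less than $d$ of both
systems have completely positive entropy, and deduced it for factor
maps between mixing prime actions of zero entropy.

These theorems assume that the target of the map is algebraic. A
stronger form of rigidity describes the maps onto \emph{all}
measure-preserving systems. The best published result of this kind
known to us is due to Einsiedler and Lindenstrauss~\cite[Cor.~1.5]{EL}.
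If $X$ is a solenoid and $\alpha$ has no virtually cyclic factor, they
show that each measurable factor is the quotient of an algebraic
factor by a finite group of affine maps. Actions on solenoids have
entropy rank one, so this does not reach the systems of~\cite{EW}.

We prove such a theorem in every entropy rank. The group may be
connected or not, and neither expansiveness nor a finiteness condition
is needed. We do assume that the entropy rank is pure. Rigidity for
mixing actions on connected groups without this assumption, asked for
at the end of~\cite{EW}, is not settled here.

We use the language of~\cite{S}. Let
$R_d=\ZZ[u_1^{\pm1},\dots,u_d^{\pm1}]$ and
$u^n=u_1^{n_1}\cdots u_d^{n_d}$. Duality identifies algebraic
$\zd$-actions $\mathsf X_M$ with countable $R_d$-modules $M$. A point
$x\in X_M$ is a homomorphism $M\to\TT=\RR/\ZZ$, and
$(\alpha^nx)(a)=x(u^na)$. Write $e(t)=\exp(2\pi it)$ and
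$e_a(x)=e(x(a))$, and let $\|t\|$ be the distance from $t\in\TT$ to
$0$. For a prime ideal $P$ we abbreviate $X_{R_d/P}$ to $X_P$, and
view it as a subgroup of $\TT^{\zd}$ through $x_n=x(u^n)$.

\begin{itemize}
\item A {\bf factor} is an invariant $\sigma$-algebra of Borel sets,
taken modulo null sets.
\item A map is {\bf affine} if it is a continuous homomorphism
followed by a translation.
\item A {\bf coset measure} is a translate of the Haar measure of a
closed subgroup, which need not be invariant.
\end{itemize}

\begin{exam}\label{x:helmet}
The `space helmet' of~\cite{EW} is the $\ZZ^3$-action dual to the ring
$M=R_3/\langle1+u_1+u_2,u_3-2\rangle$. Each ideal $J\subset M$ gives
an algebraic factor $X_J$. Identifying $x$ with $-x$ in $X_J$ gives a
further factor $X_J/\{\pm1\}$.
\end{exam}

\begin{prop}\label{p:helmet}
The space helmet has no other factors.
\end{prop}

Section~\ref{s:class} states the main theorem and derives it from
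Proposition~\ref{p:join}, a description of joinings.
Section~\ref{s:examples} contains examples and the proof of
Proposition~\ref{p:helmet}. Proposition~\ref{p:join} is proved in
Section~\ref{s:proof}.

\section{Admissible actions and factor rigidity}\label{s:class}

For a prime ideal $P\subset R_d$, let $\KK_P$ be the field of
fractions of $R_d/P$, and let $\td(P)$ be its transcendence degree.
The Krull dimension $\dim P$ of $R_d/P$ is $\td(P)+1$ in
characteristic zero and $\td(P)$ otherwise. Following the relation
between Krull dimension and entropy rank in~\cite{ELMW}, we say that
$\mathsf X_M$ has {\bf rank at most $k$} if $\dim P\le k$ for every
prime $P$ associated to $M$. It is {\bf pure} of rank $k$ if equality
always holds.

A prime $P$ is {\bf admissible of rank $k$} if $\dim P=k$ and the
monomials generate a subgroup of $\KK_P^\times$ of torsion-free rank
greater than $k$. This forces $1\le k<d$. The action $\mathsf X_M$ is
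{\bf admissible of rank $k$} if all primes associated to $M$ are.

An action is mixing if and only if the monomials are distinct modulo
each associated prime. A mixing action has zero entropy if and only if
no associated prime is principal (see~\cite{S}
or~\cite[Lemmas~2.1 and~2.2]{B}). So the following are admissible.
\begin{itemize}
\item All pure mixing actions of zero entropy. These include all
mixing prime actions of zero entropy, and all mixing $\ZZ^2$-actions
of zero entropy.
\item All actions on solenoids without virtually cyclic factors. These
have rank one.
\end{itemize}

Let $\cB$ be a factor of $\mathsf X_M$. Let $M_\cB\subset M$ be the
subgroup generated by the characters that occur in the Fourier series
of functions in $L^2(\cB)$. It is a submodule, and its dual $X_\cB$ is
the smallest algebraic factor containing $\cB$. Let $K_\cB$ be the
group of invertible affine maps of $X_\cB$ that fix every function in
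$L^2(\cB)$, with the topology of uniform convergence. The action
normalizes $K_\cB$, and the only translation in $K_\cB$ is the
identity.

\begin{theo}\label{t:main}
Let $\mathsf X$ be admissible of rank $k$, and let $\cB$ be any factor
of $\mathsf X$.
\begin{enumerate}
\item The group $K_\cB$ is compact, and $\cB$ is the $\sigma$-algebra
of $K_\cB$-invariant subsets of $X_\cB$.
\item If $\cB'$ is a factor of an action $\mathsf X'$ that is also
admissible of rank $k$, then every measurable conjugacy between $\cB$
and $\cB'$ is induced by an invertible affine map $X_\cB\to X'_{\cB'}$.
\end{enumerate}
\end{theo}

\begin{coro}\label{c:finite}
Suppose in addition that $X=X_M$ is connected and that $M\otimes\QQ$
is finitely generated over $R_d\otimes\QQ$. Suppose also that no
irreducible component of the complex variety of an associated prime is
invariant under a subtorus of positive dimension. Then $K_\cB$ is
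finite, and commutes with a sub-action of finite index.
\end{coro}

\begin{proof}
The linear parts of $K_\cB$ act faithfully on $M_\cB\otimes\CC$. By
compactness each vector has an open stabilizer, so this space is the
direct sum of its $K_\cB$-isotypic components. These are permuted by
$\zd$, with finitely many orbits.

Suppose that some orbit is infinite, and take a non-zero $w\in\zd$
orthogonal to its stabilizer. The sum of the components in the orbit
is a non-zero submodule of $M\otimes\CC$. It has a $\ZZ$-grading in
which $u^n$ has degree $\langle w,n\rangle$. Its associated primes are
therefore homogeneous, and define components invariant under the
subtorus $\{(s^{w_1},\dots,s^{w_d})\}$. This is excluded. So only
finitely many irreducible representations occur. Each has finite
image, so $K_\cB$ is finite. The last claim follows because the action
normalizes $K_\cB$.
\end{proof}

For solenoids, Corollary~\ref{c:finite} is~\cite[Cor.~1.5]{EL}. The
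theorem rests on the following statement.

\begin{prop}\label{p:join}
Let $\mathsf X_1,\dots,\mathsf X_s$ be admissible of rank $k$, and let
$\mathsf Y$ have rank at most $k$. Let $\nu$ be an invariant
probability measure on $X_1\times\dots\times X_s\times Y$ that
projects to Haar measure on each $X_i$. Then $\nu=\int m\,d\varrho(m)$
for a probability measure $\varrho$ on the set of coset measures that
project to Haar measure on each $X_i$.
\end{prop}

Coset measures are the probability measures whose Fourier coefficients
all have modulus $0$ or $1$. So the set in the proposition is weak$^*$
compact. The passage from joinings to factors below follows
Veech~\cite{V} and~\cite{EL}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $M$ and $M'$ be the dual modules, and let $\cJ$ be the set of
coset measures on $X\times X'$ with Haar marginals. For $m\in\cJ$, the
annihilator of the corresponding subgroup meets $M\times0$ and
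$0\times M'$ trivially. So it has the form
$\{(-\vartheta a,a):a\in D\}$, with $D$ a subgroup of $M'$ and
$\vartheta:D\to M$ injective. Conditioning on the first coordinate
gives a contraction $\Phi_m:L^2(X')\to L^2(X)$ with
\[
\Phi_me_a=c(a)e_{\vartheta a}\quad(a\in D),\qquad
\Phi_me_a=0\quad(a\notin D),
\]
where $c$ is a character of $D$.

Let $\Psi:L^2(\cB')\to L^2(\cB)$ be the unitary map given by a
conjugacy. The operator $\Psi\circ\EE(\cdot\mid\cB')$ comes from a
joining, so by Proposition~\ref{p:join} it equals
$\int\Phi_m\,d\varrho$. For $f\in L^2(\cB')$ we have
$\Psi f=\int\Phi_mf\,d\varrho$ and $\|\Phi_mf\|\le\|\Psi f\|$. By
strict convexity and separability, $\varrho$ is carried by the closed
set $\cJ_0$ of those $m$ for which $\Phi_m=\Psi$ on $L^2(\cB')$.

If $m\in\cJ_0$ and $f\in L^2(\cB')$, then $\|\Phi_mf\|=\|f\|$. So the
Fourier support of $f$ lies in $D$, and $\vartheta$ maps it onto that
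of $\Psi f$. Hence $\vartheta$ restricts to an isomorphism
$M'_{\cB'}\to M_\cB$. On $L^2(X'_{\cB'})$, the operator $\Phi_m$ is
thus composition with an invertible affine map
$\kappa_m:X_\cB\to X'_{\cB'}$. This proves (2).

Now take $\mathsf X'=\mathsf X$, $\cB'=\cB$ and $\Psi$ the identity.
Then $m\mapsto\kappa_m$ maps $\cJ_0$ to $K_\cB$. It is onto, as one
sees by pulling graphs back to $X\times X$. It is continuous: if
$m_j\to m$ and $a\in M_\cB$, then $\vartheta_ja=\vartheta a$ for large
$j$ and $c_j(a)\to c(a)$. So $K_\cB$ is compact. Finally, if
$f\in L^2(X_\cB)$ is $K_\cB$-invariant, then
$\EE(f\mid\cB)=\int f\circ\kappa_m\,d\varrho=f$.
\end{proof}

Thouvenot's graph argument (see~\cite{KKS}) recovers the usual form of
rigidity.

\begin{coro}\label{c:maps}
If $\mathsf X$ is admissible of rank $k$ and $\mathsf Y$ has rank at
most $k$, then every measurable equivariant map $X\to Y$ is affine
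almost everywhere.
\end{coro}

\begin{proof}
Apply Proposition~\ref{p:join} to the lift $\nu$ of $\lambda_X$ to the
graph. Almost every $m$ lives on the graph and projects to
$\lambda_X$, so it equals $\nu$. A coset measure of this kind is
carried by the graph of an affine map.
\end{proof}

This contains the main theorem of~\cite{EW}. The dual module of an
$ET$ system is annihilated by a monic $g(u_3)$ and by an $f(u_1,u_2)$
with triangular Newton polygon and corner coefficients $\pm1$. So it
has rank at most two. The source in~\cite{EW} is also mixing, and the
sub-action generated by its second and third generators has completely
positive entropy. For each associated prime $P$, the ideal
$P\cap\ZZ[u_2^{\pm1},u_3^{\pm1}]$ is then
principal~\cite[Th.~20.8]{S}. It contains $g$, so it is generated by a
factor of $g$. Hence $\dim P=2$, and the source is admissible of rank
two. Theorem~\ref{t:main} describes its factor maps onto arbitrary
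systems.

\section{Examples}\label{s:examples}

\begin{proof}[Proof of Proposition~\ref{p:helmet}]
Let $\cB$ be a non-trivial factor, so that $J=M_\cB$ is a non-zero
ideal. The variety of $M$ is a line that is not a coset of a subtorus.
By Corollary~\ref{c:finite}, $K_\cB$ is finite and commutes with
$\alpha^n$ for $n\in q\ZZ^3$, for some $q\ge1$.

The field of fractions of $M$ is $\QQ(u_1)$, and it is generated by
$u_1^q$ and $(1+u_1)^q$. Indeed, a conjugate of $u_1$ over the field
they generate has the form $\zeta u_1$, with
$1+\zeta u_1=\zeta'(1+u_1)$ for roots of unity $\zeta,\zeta'$, and
this forces $\zeta=1$. So each linear part acts on $J$ as
multiplication by a root of unity in $\QQ(u_1)$, that is, by $\pm1$.
Thus $K_\cB$ is trivial or is generated by one map $x\mapsto c-x$. In
the second case $c$ is fixed by the action, so $c=2c$ and $c=0$.
\end{proof}

Write $S_j$ for the dual of $\ZZ[1/j]$.

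\begin{exam}
The group $K_\cB$ can be infinite. Let $\ZZ^3$ act on $S_6^{\ZZ}$ by
multiplication by $2$, multiplication by $3$, and the shift. This
action is admissible of rank two. It normalizes the group
$\{\pm1\}^{\ZZ}$ of sign changes, and the quotient is the factor
$(S_6/\{\pm1\})^{\ZZ}$.
\end{exam}

\begin{exam}\label{x:impure}
The associated primes cannot be allowed different ranks, even on a
connected group. Let $\ZZ^4$ act on $S_6^{\ZZ^2}\times S_{35}$ as
follows. The first two generators multiply the first factor by $2$ and
by $3$, and fix the second. The last two shift the first factor, and
multiply the second by $5$ and by $7$. The two associated primes are
admissible, of ranks three and one. For any non-constant measurable
$\epsilon:S_{35}\to\{\pm1\}$, the map
\[
(y,x)\longmapsto\bigl((\epsilon(5^i7^jx)\,y_{i,j})_{i,j},\,x\bigr)
\]
is a conjugacy that is not affine. This action is not mixing.
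Bhattacharya~\cite{B0} has given mixing counterexamples on
zero-dimensional groups.
\end{exam}

The condition on the rank of the group of monomials cannot be deleted
either. The $\ZZ^2$-action dual to $R_2/\langle1+u_1+u_2\rangle$ is
mixing and pure of rank two. It is a Bernoulli shift, and has many
non-affine automorphisms~\cite[Ex.~1]{EW}.

\section{Proof of Proposition~\ref{p:join}}\label{s:proof}

We draw two points $z,\tilde z$ that nearly agree on a thin slab
around a $k$-plane, and examine $\delta=z-\tilde z$ on a parallel
plane. At a suitable distance $\delta$ has little entropy there, so it
is nearly independent of $\tilde z$. Yet its coordinates in the $X_i$
are already equidistributed. Together these facts give invariance
under translation.

Two ingredients come from Bhattacharya's proof in~\cite{B}: the use of
valuations to find points that vanish on a half-space, and the idea of
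playing a zero-entropy difference against completely positive entropy.
There the difference is supplied by a map. For a joining we have to
construct it, and Lemma~\ref{l:scale} serves that purpose.

Below, $C$ denotes constants that may change from line to line, and a
$k$-plane is a $k$-dimensional real subspace of $\RR^d$.

\subsection*{Counting orbits}

Let $L$ be a Noetherian module and $Z=X_L$, and fix a finite set
$F\subset L$. For bounded $B\subset\RR^d$ put
\[
\rho_B(z,z')=\max\{\|(z-z')(u^na)\|:n\in B\cap\zd,\ a\in F\}.
\]
Let $\sep_\eta(B)$ be the largest size of a subset of $Z$ whose points
are at mutual $\rho_B$-distance greater than $\eta$.

\begin{lemm}\label{l:growth}
If $\mathsf X_L$ has rank at most $k$, then
$\limsup_{r\to\infty}r^{-k}\log\sep_\eta([-r,r]^d)$ is bounded
independently of $\eta>0$.
\end{lemm}

\begin{proof}
The module $L$ embeds in a finite sum of primary modules with the same
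associated primes, and characters extend. So we may assume that $L$ is
$P$-primary. Let $t$ be a subset of the variables that forms a
transcendence basis of $\KK_P$, and let $S=\ZZ[t]\setminus P$. Then
$L$ embeds in $S^{-1}L$, which is finitely generated over
$S^{-1}\ZZ[t]$. Choose generators $v_1,\dots,v_l$ that include $F$,
and choose $b\in S$ such that every $bu_i^{\pm1}v_j$ lies in
$\sum_{j'}\ZZ[t]v_{j'}$.

For an integer $r$ and $n\in[-r,r]^d$, each $u^nv_j$ is an integer
combination, of $\ell^1$-norm at most $e^{Cr}$, of the elements
$b^{-dr}t^mv_{j'}$ with $|m|\le Cr$. There are $O(r^{\td(P)})$ such
elements. In characteristic zero it is enough to specify the values of
a character on them to within $\eta e^{-Cr}$. This gives
$\log\sep_\eta\le Cr^{k-1}(r+\log(1/\eta))$ for small $\eta$. In
positive characteristic the values lie in a fixed finite group, so
$\log\sep_\eta\le Cr^k$.
\end{proof}

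\subsection*{Planes and half-spaces}

Given a $k$-plane $E$, call a finite set $A\subset\zd$ {\bf flat} if
every vector in $A-A$ lies within $2d$ of $E$. Call a prime $P$
{\bf diffuse} along $E$ if for each $\gamma>0$ there is a
$\kappa\in(0,1)$ such that
\begin{equation}\label{e:moment}
\int_{X_P}\Bigl|\sum_{n\in A}c_ne(x_n)\Bigr|^{2N}d\lambda_{X_P}
\le(\gamma|A|)^{2N}
\end{equation}
for all flat $A$, all $|c_n|\le1$, and all integers
$1\le N\le\kappa|A|$.

Let $\Gamma_P$ be the group of $n\in\zd$ for which $u^n\in\KK_P$ is
algebraic over the prime field. Let $\Theta_P\subset\Gamma_P$ consist
of those $n$ for which $u^n$ is a root of unity. Their real spans are
written $\RR\Gamma_P$ and $\RR\Theta_P$. If $P$ is admissible of rank
$k$, then $\dim\RR\Theta_P\le d-k-1$. We call integer vectors
{\bf $P$-independent} if their monomials are algebraically independent
in $\KK_P$.

\begin{lemm}\label{l:diffuse}
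Let $\dim P=k$. Suppose that the $k$-plane $E$ contains $\td(P)$
vectors that are $P$-independent, and that $E\cap\RR\Theta_P=0$. Then
$P$ is diffuse along $E$.
\end{lemm}

\begin{proof}
It is enough to find, for each $\varepsilon>0$, an integer $q$ with
the following property.
\begin{quote}
$(*)$ For each flat $A$ inside a coset of $q\zd$, there are a random
$h\in X_P$ and independent $\zeta_n\in\TT$ with $\EE e(\zeta_n)=0$ and
$\|h_n-\zeta_n\|\le\varepsilon$ for $n\in A$.
\end{quote}
Indeed, for such a set $A$ we may replace $x$ by $x+h$, with $h$
independent of $x$, and condition on $x$. Khintchine's inequality then
bounds the $L^{2N}$-norm of the sum by
$C\sqrt{N|A|}+2\pi\varepsilon|A|$. Adding over the cosets of $q\zd$
gives $C\sqrt{Nq^d|A|}+2\pi\varepsilon|A|$ for any flat $A$. This
implies~\eqref{e:moment}.

In characteristic $p$ the plane $E$ is rational, and the monomials
from $E\cap\zd$ are linearly independent over $\FF_p$. For large $q$,
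a set $A$ as in $(*)$ lies in a translate of $E$. So we can take $h$
Haar distributed and $\zeta_n=h_n$.

Now assume characteristic zero. Let $n_1,\dots,n_{k-1}\in E$ be
$P$-independent, with real span $E'$, and complete them to a basis of
$E$ by a vector $n_k$. Since $E'\cap\RR\Gamma_P=0$, the space
$E\cap\RR\Gamma_P$ has dimension at most one. Suppose that it is
spanned by $b\ne0$. The logarithmic embedding of $\Gamma_P/\Theta_P$
is injective and discrete, and $b\notin\RR\Theta_P$. So the number
field $\FF=\QQ(u^n:n\in\Gamma_P)$ has a place $v$ such that the linear
extension of $n\mapsto\log|u^n|_v$ is non-zero at $b$.

In both cases below we let the $\zeta_n$ be independent and uniform.
We build $h$ from the shifts of a single solution $\psi$, as is done
with homoclinic points in~\cite{LS}.

\emph{Case 1: $b$ exists and $v$ lies over a prime $p$.} Let $\Lambda$
be the lattice $E'\cap\zd$. Extend $v$ to $\FF(u^n:n\in\Lambda)$ as
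the Gauss valuation, and then to $\KK_P$. Write it additively, with
$v(p)=1$. The linear function $\ell(n)=v(u^n)$ has
$E\cap\ker\ell=E'$. Fix $s$ with $p^{-s}\le\varepsilon$.

If $f\in\ZZ[u^n:n\in\Lambda]$ has $v(f)\ge s$, then $p^s$ divides all
its coefficients. So there is a $\psi\in X_P$ that vanishes on
$\{v\ge s\}$ and sends each such polynomial $f$, whatever its
valuation, to $p^{-s}$ times its constant term. A vector $n$ within
$2d$ of $E$ with $0\le\ell(n)<s$ is at bounded distance from $E'$. If
also $n\in q\zd$ and $q$ is large, then $n\in\Lambda$. Hence
$\psi_0=p^{-s}$, while $\psi_n=0$ for all non-zero $n\in A-A$ with
$\ell(n)\ge0$.

Go through the points $a\in A$ in order of decreasing $\ell$. At $a$,
add the integer multiple of $(\psi_{n-a})_n$ that brings coordinate
$a$ within $\varepsilon$ of $\zeta_a$. Earlier coordinates do not
change, so $(*)$ holds.

\emph{Case 2: $v$ is archimedean, or $E\cap\RR\Gamma_P=0$.} Let $V$ be
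an irreducible component of the complex variety of $P$. If $b$ exists,
choose $V$ so that the monomials from $\Gamma_P$ take on $V$ the
values given by an embedding of $\FF$ that induces $v$. Near a general
point, write the points of $V$ as $\exp\omega(s)$, using the
holomorphic coordinates $s_i=\langle n_i,\omega\rangle$ for $i<k$. Put
$g(s)=\langle n_k,\omega(s)\rangle$. We claim that at some point
\begin{equation}\label{e:transverse}
\Rea g\ne\sum_{i<k}\frac{\partial g}{\partial s_i}\Rea s_i.
\end{equation}

Suppose not. Applying $\partial/\partial\bar s_i$ shows that
$\partial g/\partial s_i$ is real, and hence is a constant $a_i$. So
for $b'=n_k-\sum a_in_i$, the function $\langle b',\omega\rangle$ is a
purely imaginary constant. Thus $\sum b'_i\,du_i/u_i=0$ on $V$. Taking
residues on a normal projective model gives
$\sum b_i'\operatorname{ord}_D(u_i)=0$ for every prime divisor $D$.
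The integer solutions of these equations give monomials that are
constant on $V$, so they lie in $\Gamma_P$. Therefore $b'$ is a
non-zero vector of $E\cap\RR\Gamma_P$ with
$\Rea\langle b',\omega\rangle=0$. This contradicts the choice of $V$,
and proves the claim.

At a point satisfying~\eqref{e:transverse}, let $\ell$ be the linear
function $\langle\cdot,\Rea\omega\rangle$ on $E$. Condition
\eqref{e:transverse} says that $\ell$ is not tangent to the
hypersurface $\{\langle\cdot,\omega(s)\rangle|_E\}$ in the complex
dual of $E$. So $\ell\neq0$, and with $E''=\ker\ell$ the map
$s\mapsto\langle\cdot,\omega(s)\rangle|_{E''}$ is locally
biholomorphic. Its value at our point is purely imaginary. Inverting
it, we get a smooth family $\omega_y$, for $y$ in a small open subset
of $E''$, with $\exp\omega_y\in V$ and
$\langle m,\omega_y\rangle=i\langle m,y\rangle$ for $m\in E''$. Fix
$b_0\in E$ with $\ell(b_0)=1$. We may assume that
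$\Rea\langle b_0,\omega_y\rangle\ge1/2$. For a smooth real bump
function $\phi$ of integral one, put
\[
\psi_n=\Rea\int e^{\langle n,\omega_y\rangle}\phi(y)\,dy.
\]
(For $k=1$ there is a single $y$ and no integral.) This is a real
solution of the relations in $P$, and $\psi_0=1$.

Extend $\ell$ by zero on $E^\perp$. Suppose that $n$ is within $2d$ of
$E$, and that its projection to $E$ is $m-rb_0$ with $m\in E''$ and
$r\ge0$. Integrating by parts $k$ times gives
\[
|\psi_n|\le C(1+r)^ke^{-r/2}(1+|m|)^{-k}.
\]
So $\sum|\psi_n|$ converges over the $n$ within $2d$ of $E$ with
$\ell(n)\le0$. For large $q$, the non-zero $n\in q\zd$ contribute less
than $\varepsilon$. Go through $A$ in order of increasing $\ell$. At
$a$, add $c(\psi_{n-a})_n$ modulo one, with $c\in[0,1)$ chosen to make
coordinate $a$ equal to $\zeta_a$. Later steps change that coordinate
by less than $\varepsilon$ in total, so $(*)$ holds.
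\end{proof}

Say that $P$ has {\bf noise} in the direction of a unit vector $w$ if
there is a $c>0$ such that, for all large $\sigma$, some random
$h\in X_P$ has the following two properties.
\begin{enumerate}
\item[(N1)] If $\langle w,n\rangle\le-\sigma$, then
$\EE\|h_n\|\le e^{-c\sigma}$. In positive characteristic, $h_n=0$ for
these $n$.
\item[(N2)] $\EE e(h(g))=0$ for each $g\in R_d\setminus P$ that is
supported in $\{|n|\le c\sigma\}$ and has $\ell^1$-norm at most
$\sigma^{d+1}$.
\end{enumerate}

\begin{lemm}\label{l:planes}
Any finite set of primes that are admissible of rank $k$ can be listed
as $P_1,\dots,P_r$, with unit vectors $w_i$ and $k$-planes
$E_i\perp w_i$, so that $P_i$ has noise in direction $w_i$ and $P_j$
is diffuse along $E_i$ for all $j\ge i$.
\end{lemm}

\begin{proof}
The corank of $\Gamma_P$ in $\zd$ is at least $\td(P)$. Call $P$
\emph{split} if equality holds. An admissible prime of positive
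characteristic is not split, since there $\Gamma_P=\Theta_P$. List the
primes of positive characteristic first, then the split primes, and
then the rest. Fix $i$ and write $P=P_i$. In the choices below we use
that a lattice is not a finite union of subgroups of smaller rank.

\emph{Suppose that $P$ is not split}, so that $\td(P)\ge1$. Call a
non-zero $w\in\zd$ \emph{bad} for $P_j$ if $w^\perp$ does not contain
$\td(P_j)$ vectors that are $P_j$-independent. Let $W_j$ be the real
span of the bad vectors. Transcendence degree is submodular. So the
monomials orthogonal to $l$ linearly independent bad vectors generate
a field of transcendence degree at most $\td(P_j)-l$. Hence
$\dim W_j\le\td(P_j)$, with equality only if $P_j$ is split. By our
ordering, $\dim W_j\le\td(P)-1$ for all $j\ge i$.

Choose, one at a time, $\td(P)-1$ vectors that are $P$-independent,
such that for $j\ge i$ no non-zero vector of $W_j$ is orthogonal to
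all of them. Over the field generated by their monomials, $\KK_P$ is a
function field in one variable. Let $v$ be a place of this function
field at which some $u_l$ has a pole. The integer vector
$(v(u_1),\dots,v(u_d))$ is non-zero and lies in none of these $W_j$.
Let $w_i$ be the unit vector opposite to it.

Let $h$ be Haar distributed on the annihilator of
$\{g\in R_d/P:v(g)\ge\sigma\}$. Then (N1) holds with $h_n=0$. If
$g\notin P$ is supported in $\{|n|\le c\sigma\}$, its divisor of poles
has degree at most $Cc\sigma$. So $v(g)\le Cc\sigma$, and (N2) holds
for small $c$.

Finally choose $n_1,\dots,n_k\in w_i^\perp\cap\zd$ one at a time. For
each $j\ge i$ require that the first $\td(P_j)$ of them be
$P_j$-independent, and that $n_l$ avoid the span of $\Theta_{P_j}$ and
$n_1,\dots,n_{l-1}$. That span has dimension at most $d-2$, so each
requirement excludes only a subgroup of rank less than $d-1$. Let
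$E_i$ be the span of $n_1,\dots,n_k$, and apply Lemma~\ref{l:diffuse}.

\emph{Suppose that $P$ is split.} All $P_j$ with $j\ge i$ have
characteristic zero. Choose $k-1$ vectors that are $P_j$-independent
for all these $j$, and let $E'$ be their span. Then
$\RR^d=\RR\Gamma_P\oplus E'$. Admissibility gives
$\Gamma_P\ne\Theta_P$. So the number field
$\FF=\QQ(u^n:n\in\Gamma_P)$ has a place $v$ at which some $|u^n|_v$
differs from one. Define $\tilde w\perp E'$ by
$\langle\tilde w,n\rangle=\log|u^n|_v$ for $n\in\Gamma_P$, and put
$w_i=\tilde w/|\tilde w|$. Choose a real vector in $w_i^\perp$ outside
the spaces $E'+\RR\Theta_{P_j}$, which have dimension at most $d-2$.
Together with $E'$ it spans a plane $E_i$ to which
Lemma~\ref{l:diffuse} applies.

To construct the noise, write $\zd=\Gamma_P\oplus\Lambda$. Each
$g\in R_d/P$ is uniquely a sum $\sum_{m\in\Lambda}g_mu^m$ with
$g_m\in\ZZ[u^n:n\in\Gamma_P]\subset\FF$. Let $\psi:\FF_v\to\TT$ be a
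non-trivial continuous character. Let $\xi_m\in\FF_v$ be independent
and identically distributed, with finite first moment and compactly
supported characteristic function. Choose $a_m\in\FF_v$ with $|a_m|_v$
within a constant factor of
$\exp(\langle\tilde w,m\rangle+|\tilde w|\sigma/2)$, and put
\[
h(g)=\sum_m\psi(g_ma_m\xi_m).
\]
Then $\EE\|h_n\|\le C\exp(\langle\tilde w,n\rangle+|\tilde w|\sigma/2)$,
which gives (N1). For $g$ as in (N2), some $g_m$ with
$|m|\le Cc\sigma$ is non-zero. By the product formula,
$|g_m|_v\ge e^{-Cc\sigma}\sigma^{-C}$. If $c$ is small and $\sigma$ is
large, $g_ma_m$ therefore lies outside the support of the
characteristic function. This gives (N2).
\end{proof}

\subsection*{Information along a plane}

We write $I(U;W\mid\cF)=H(U\mid\cF)-H(U\mid W,\cF)$ for conditional
mutual information. The first lemma is a standard change of measure.

\begin{lemm}\label{l:info}
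Let $W=(W_n)_{n\in A}$ be finitely many random variables in the unit
disc. Let $U$ be finite-valued, $\cE$ an event and $\cF$ a
$\sigma$-algebra. Suppose that
\[
\PP\Bigl(\cE\cap\Bigl\{\Bigl|\sum c_nW_n\Bigr|>\gamma|A|\Bigr\}
\Bigm|\cF\Bigr)\le e^{-N}
\]
for all constants $|c_n|\le1$. Then
\[
\frac1{|A|}\sum_{n\in A}\|\EE(W_n\mid U,\cF)\|_1\le
\gamma+\PP(\cE^c)+\frac{I(U;W\mid\cF)+2\log2}{N}.
\]
\end{lemm}

\begin{proof}
Choose $(U,\cF)$-measurable $c_n$ of modulus one that make
$c_n\EE(W_n\mid U,\cF)$ non-negative. Let $\cE'$ be the event in the
hypothesis for these $c_n$. The left side of the conclusion is at most
$\gamma+\PP(\cE^c)+\PP(\cE')$. Under the law that makes $U$
conditionally independent of $(W,1_\cE)$ given $\cF$, the event $\cE'$
has probability at most $e^{-N}$. The relative entropy of the true law
with respect to this one is at most $I(U;W\mid\cF)+\log2$. By data
processing it is at least $N\PP(\cE')-\log2$.
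\end{proof}

Now let $\nu$ be an invariant probability measure on $Z$, and fix a
$k$-plane $E$. Let $A_r$ be the flat set of $n\in\zd$ with $|n|\le r$
that lie within $d$ of $E$. Its size is comparable to $r^k$. For a
finite partition $\xi$, put $\xi^{A}=\bigvee_{n\in A}\alpha^{-n}\xi$.
For an invariant $\sigma$-algebra $\cC$, let $\Pi_E(\cC)$ consist of
the sets whose two-set partition $\xi$ satisfies
$H(\xi^{A_r}\mid\cC)=o(r^k)$. By subadditivity of entropy this is an
invariant $\sigma$-algebra containing $\cC$, and all its finite
partitions satisfy the same estimate.

The next lemma is a finitary form of the relative disjointness of
completely positive entropy from zero entropy. The use of
conditionally independent copies comes from Glasner, Thouvenot and
Weiss~\cite{GTW}.

\begin{lemm}\label{l:indep}
Suppose that $\Pi_E(\cC)=\cC$. Let $f$ be bounded with
$\EE(f\mid\cC)=0$, and let $\gamma>0$. There is an $\varepsilon>0$
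with the following property. Let $A$ be flat with
$|A|\ge1/\varepsilon$. Let $V$ be a finite-valued random variable,
coupled in any way with a point $z$ of law $\nu$, such that
$H(V)\le\varepsilon|A|$. Then
\[
\frac1{|A|}\sum_{n\in A}\|\EE(f(\alpha^nz)\mid V,\cC)\|_1\le\gamma.
\]
\end{lemm}

\begin{proof}
Call $G\in L^2(\nu)$ \emph{$\beta$-cheap} if for all large $r$ there
are finite-valued variables $W$ and $T$, coupled with $z$, such that
\begin{itemize}
\item $T$ is independent of $z$, and $H(W\mid T)\le\beta r^k$;
\item for each $m\in A_r$, some $(W,T,\cC)$-measurable $G_m$ satisfies
$\|G_m-G(\alpha^mz)\|_2\le\beta$.
\end{itemize}
A function that is $\beta$-cheap for all $\beta>0$ is
$\cC$-measurable. To see this, let $\xi$ be the partition given by
$\{\Rea G>a\}$, where $\nu(\Rea G=a)=0$. Then
\[
H(\xi^{A_r}\mid\cC)\le H(W\mid T)+
\sum_{m\in A_r}H(\alpha^{-m}\xi\mid W,T,\cC).
\]
By Fano's inequality each term of the sum is uniformly small when
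$\beta$ is small. So $\xi\subset\Pi_E(\cC)$, and the imaginary part is
treated in the same way. Also, a convex combination of
$\beta_j$-cheap functions is $(\sum\beta_j)$-cheap: take the couplings
to be conditionally independent given $z$.

Suppose that the conclusion fails for some $\varepsilon<1$, $A$ and
$V$. There are functions $g_n(v,z)$, bounded by one and
$\cC$-measurable in $z$, with
$\sum_n\EE[f(\alpha^nz)g_n(V,z)]>\gamma|A|$. Let $\pi(v\mid z)$ be the
conditional law of $V$, and set
\[
G(z)=\frac1{|A|}\sum_{n\in A}\sum_v
\pi(v\mid\alpha^{-n}z)\,g_n(v,\alpha^{-n}z).
\]
Then $|G|\le1$ and $\int fG\,d\nu>\gamma$.

Put $s=\varepsilon^{-1/2}$. Given $z$, draw independent variables
$V_t$ with laws $\pi(\cdot\mid\alpha^tz)$, for $t\in A_r-A$.
Independently, form $T\subset A_r-A$ by keeping each point with
probability $s/|A|$. Let $W=(V_t)_{t\in T}$ and
\[
G_m=\frac1s\sum_{t\in T\cap(m-A)}g_{m-t}(V_t,\alpha^tz).
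\]
Given $z$, this has mean $G(\alpha^mz)$ and variance at most $1/s$.
Since $A$ is flat, for large $r$ we have
\[
H(W\mid T)\le s\varepsilon|A_r-A|\le C\varepsilon^{1/2}r^k,
\]
where $C$ depends only on $d$. So $G$ is $C\varepsilon^{1/4}$-cheap.

If the lemma is false, we thus obtain $2^{-j}$-cheap functions
$G^{(j)}$ with $|G^{(j)}|\le1$ and $\int fG^{(j)}d\nu>\gamma$. Let $G$
be a weak limit point. By Mazur's lemma, $G$ is a norm limit of convex
combinations of arbitrarily late terms. So it is $\beta$-cheap for
every $\beta$, and hence $\cC$-measurable. This gives
$\int fG\,d\nu=0$, a contradiction.
\end{proof}

\subsection*{Choosing a scale}

Assume from now on that $Z=X_L$, where $L$ is Noetherian and
$\mathsf X_L$ has rank at most $k$. Fix a unit cube $Q\subset E$ with
a vertex at $0$, and let $B(R,\tau)$ be the closed $\tau$-neighbourhood
of $RQ$ in $\RR^d$. Fix $\chi\in L$ and a partition of $\TT$ into equal
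half-open arcs. Let $\Xi_B$ be the partition of $Z$ that records the
arc containing $z(u^n\chi)$ for each $n\in B\cap\zd$. A finite Borel
partition of $Z$ is {\bf $\eta$-fine} on $B$ if its atoms have
$\rho_B$-diameter at most $\eta$.

\begin{lemm}\label{l:scale}
Let $\cC$ be an invariant $\sigma$-algebra and let $\varepsilon>0$.
There are $\eta\in(0,\varepsilon)$ and $\theta\in(0,1/4]$ with the
following property. For every $\varepsilon'>0$ there are arbitrarily
large $R$, together with $t\in\RR^d$ and $\tau\le\sigma=\theta R$,
such that the sets
\[
B_0=t+B(R,\tau),\quad B_1=t+B(R,\sigma),\quad B_2=t+B(R,4\sigma)
\]
and some partition $U$ that is $\eta$-fine on $B_0$ satisfy
\begin{align}
\log\sep_\eta(B_2)-\log\sep_{3\eta}(B_0)&\le\varepsilon R^k,
\label{e:sep}\\
I(U;\Xi_{B_2}\mid\Xi_{B_1}\vee\cC)&\le\varepsilon'R^k.\label{e:mut}
\end{align}
\end{lemm}

\begin{proof}
Let $\LIM$ be a Banach limit in $l$. All integrals are over
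$t\in[0,1)^d$. For $i\ge0$ put
\[
\varphi(i,\eta)=\LIM_l2^{-lk}\int\log\sep_\eta(t+B(2^l,2^{l-i}))\,dt.
\]
This is non-increasing in both variables, and bounded by
Lemma~\ref{l:growth}. Let $\varphi(\eta)=\lim_i\varphi(i,\eta)$.
Choose $\eta<\varepsilon$ with
$\varphi(\eta)-\varphi(3\eta)<\varepsilon/4$. Then choose $i\ge2$ with
$\varphi(i-2,\eta)<\varphi(\eta)+\varepsilon/4$, and put
$\theta=2^{-i}$. For every $j\ge i$,
\begin{equation}\label{e:phi}
\varphi(i-2,\eta)-\varphi(j,3\eta)<\varepsilon/2.
\end{equation}

Let $b_t(R,\tau,\sigma)$ be the infimum of
$H(U\mid\Xi_{t+B(R,\sigma)}\vee\cC)$ over partitions $U$ that are
$\eta$-fine on $t+B(R,\tau)$. It is $\zd$-periodic in $t$,
non-decreasing in $\tau$ and non-increasing in $\sigma$. It is at most
$\log\sep_{\eta/2}(t+B(R,\tau))$. The cube $2RQ$ is a union of $2^k$
translates of $RQ$. Joining the corresponding partitions gives
\begin{equation}\label{e:subadd}
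\int b_t(2R,\tau,\sigma)\,dt\le2^k\int b_t(R,\tau,\sigma)\,dt.
\end{equation}
For $j,j'\ge0$ put
\[
\beta(j,j')=\LIM_l2^{-lk}\int b_t(2^l,2^{l-j},2^{l-j'})\,dt.
\]
This is finite, non-increasing in $j$ and non-decreasing in $j'$.
By~\eqref{e:subadd} and the shift invariance of $\LIM$, we also have
$\beta(j+1,j'+1)\le\beta(j,j')$. So $\lim_j\beta(j,j')$ is both
non-decreasing and non-increasing in $j'$, and hence is constant.
Choose $j\ge i$ with
\begin{equation}\label{e:beta}
\beta(j,i)-\beta(j,i-2)<\varepsilon'/4.
\end{equation}

Take $R=2^l$ and $\tau=2^{l-j}$. The differences in~\eqref{e:phi}
and~\eqref{e:beta} are averages over $l$ and $t$ of non-negative
quantities. Divide them by $\varepsilon$ and $\varepsilon'/2$
respectively, and add; the sum is less than one. So for infinitely
many $l$ there is a $t$ that satisfies both~\eqref{e:sep} and
\[
b_t(R,\tau,\sigma)-b_t(R,\tau,4\sigma)\le\varepsilon'R^k/2.
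\]
Choose $U$ within $1$ of the infimum defining $b_t(R,\tau,\sigma)$.
Since $\Xi_{B_2}$ refines $\Xi_{B_1}$, this gives~\eqref{e:mut} for
large $R$.
\end{proof}

\subsection*{Translation invariance}

For an invariant $\sigma$-algebra $\cC$, let $G_\cC(z)$ be the group of
translations that preserve the conditional measure $\nu_z^\cC$. Its
annihilator is generated by the $a\in L$ with
$\EE(e_a\mid\cC)(z)\ne0$. For $\chi\in L$, write
$z^\chi=(z(u^n\chi))_n\in\TT^{\zd}$.

\begin{lemm}\label{l:key}
Let $P$ have noise in direction $w$ and be diffuse along the $k$-plane
$E\perp w$. Suppose that $\Pi_E(\cC)=\cC$, and that the conditional
law of $z^\chi$ given $\cC$ is invariant under translation by $X_P$.
Then $\chi\notin G_\cC(z)^\perp$ almost surely.
\end{lemm}

\begin{proof}
Suppose not. Then there are $a_1,\dots,a_s\in L$ with sum $\chi$, and
a $\gamma_0>0$, such that the functions $M_j=\EE(e_{a_j}\mid\cC)$ all
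have modulus at least $\gamma_0$ on a set $D\in\cC$ of positive
measure. Take $F=\{a_1,\dots,a_s\}$ and $f_j=e_{a_j}-M_j$.

Fix $\gamma>0$, and use arcs of length at most $\gamma/2\pi$ to define
$\Xi$. We apply Lemma~\ref{l:scale}, choosing $\varepsilon\le\gamma$
and then $\varepsilon'$ as described below, and taking $R$ large. Let
\[
A=\zd\cap\bigl(t+3\sigma w+B(R,d)\bigr).
\]
This flat set lies in $B_2$, and $|A|\ge c_0R^k$ with $c_0=c_0(d)>0$.
We choose $\varepsilon$ so that $\varepsilon/c_0$ is small enough for
Lemma~\ref{l:indep}, applied to $\gamma$ and each $f_j$. This fixes
$\eta$ and $\theta$.

\emph{Step 1: $U$ does not predict $\chi$ on $A$.} Let $c$ be the
constant in the definition of noise, and let $\kappa$ correspond to
$\gamma$ in~\eqref{e:moment}. By subdividing $RQ$ into equal cubes,
partition $A$ into pieces of diameter at most $c\sigma$, each with at
least $c_1\sigma^k$ points. Here $c_1>0$ depends only on $c$ and $d$.
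Put $N=\lfloor\kappa c_1\sigma^k\rfloor$ and
$\varepsilon'=\gamma\kappa c_1\theta^k/2$.

Fix a piece $A'$ and a point $n_0\in A'$. Let $h$ be the noise for
$\sigma$, independent of $z$, with its origin shifted to $n_0$.
Expanding the $2N$-th moment and using (N2) shows
that~\eqref{e:moment} holds on $A'$ with $h$ in place of a Haar
distributed point. Put $x=z^\chi$ and $x'=x-h$. By the invariance
hypothesis, $(x',\cC)$ is independent of $h$ and has the same law as
$(x,\cC)$. Since $e(x_n)=e(x'_n)e(h_n)$, Markov's inequality gives
\begin{equation}\label{e:tail}
\PP\Bigl(\Bigl|\sum_{n\in A'}c_ne(x_n)\Bigr|>3\gamma|A'|
\Bigm|x',\cC\Bigr)\le e^{-N}
\end{equation}
whenever $|c_n|\le1$.

Let $\cE$ be the event that $x_n$ and $x'_n$ lie in the same arc for
all $n\in B_1\cap\zd$. These $n$ satisfy
$\langle w,n-n_0\rangle\le-\sigma$. In characteristic zero each $x_n$
is uniform, so (N1) gives $\PP(\cE^c)\le CR^de^{-c\sigma}$, which
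tends to zero. In positive characteristic $\cE$ is certain.

Let $W_n$ be the value of $e$ at the left end of the arc containing
$x_n$, so that $|W_n-e(x_n)|\le\gamma$. Let
$\cE_1=\{|\sum_{A'}c_nW_n|>4\gamma|A'|\}$. Write $\Xi(x)$ and
$\Xi(x')$ for the lists of arcs over $B_1$. For each possible list
$\xi$, \eqref{e:tail} gives
\begin{align*}
\PP(\cE\cap\cE_1\cap\{\Xi(x)=\xi\}\mid\cC)
&\le\PP(\cE_1\cap\{\Xi(x')=\xi\}\mid\cC)\\
&\le e^{-N}\,\PP(\Xi(x)=\xi\mid\cC).
\end{align*}
So Lemma~\ref{l:info} applies with $\cF=\Xi_{B_1}\vee\cC$ and
$4\gamma$ in place of $\gamma$. The variables $W_n$ are
$\Xi_{B_2}$-measurable, so~\eqref{e:mut} bounds the information term.
Dropping $\Xi_{B_1}$ from the conditioning and summing over the
pieces, we obtain for large $R$
\begin{equation}\label{e:unpred}
\frac1{|A|}\sum_{n\in A}\|\EE(e_\chi\circ\alpha^n\mid U\vee\cC)\|_1
\le7\gamma.
\end{equation}

\emph{Step 2: a difference of small entropy.} Let $z$ and $\tilde z$
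have law $\nu$ and be conditionally independent over $U\vee\cC$. Put
$\delta=z-\tilde z$. Then $\delta$ lies in the set
$\Delta=\{y:\rho_{B_0}(y,0)\le\eta\}$.

Let $\mathcal D$ be a maximal subset of $\Delta$ that is
$\eta$-separated on $B_2$. If $\mathcal S\subset Z$ is
$3\eta$-separated on $B_0$, then the $|\mathcal S||\mathcal D|$ sums
of a point of $\mathcal S$ and a point of $\mathcal D$ are
$\eta$-separated on $B_2$. So~\eqref{e:sep} gives
$\log|\mathcal D|\le\varepsilon R^k$. Let $V\in\mathcal D$ be a point
within $\eta$ of $\delta$ on $B_2$. Then $H(V)\le\varepsilon R^k$, so
Lemma~\ref{l:indep} applies to $V$ and $\tilde z$.

\emph{Step 3: the contradiction.} We have
\[
e_{a_j}(\alpha^nz)=e(\delta(u^na_j))
\bigl(M_j(\alpha^n\tilde z)+f_j(\alpha^n\tilde z)\bigr).
\]
Take conditional expectations given $\cC$, noting that
$\cC$-measurable functions agree at $z$ and $\tilde z$. In the term
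containing $f_j$, replace $\delta$ by $V$, at a cost of at most
$4\pi\eta$. Lemma~\ref{l:indep} then gives
\[
\frac1{|A|}\sum_{n\in A}\Bigl\|(M_j\circ\alpha^n)
\bigl(1-\EE(e(\delta(u^na_j))\mid\cC)\bigr)\Bigr\|_1
\le\gamma+4\pi\eta\le14\gamma.
\]
Since $\chi=\sum a_j$ and
$1-\cos(\sum y_j)\le s\sum(1-\cos y_j)$, it follows that
\[
\frac1{|A|}\sum_{n\in A}\EE\bigl[1_D(\alpha^nz)
\bigl(1-\Rea e(\delta(u^n\chi))\bigr)\bigr]\le14s^2\gamma/\gamma_0.
\]
On the other hand, conditional independence gives
\[
\EE\bigl[1_D(\alpha^nz)\,e(\delta(u^n\chi))\bigr]=
\int(1_D\circ\alpha^n)\,
|\EE(e_\chi\circ\alpha^n\mid U\vee\cC)|^2\,d\nu.
\]
By~\eqref{e:unpred}, the average of this over $A$ is at most
$7\gamma$. So $\nu(D)\le7\gamma+14s^2\gamma/\gamma_0$. As $\gamma$ was
arbitrary, $\nu(D)=0$, a contradiction.
\end{proof}

\subsection*{End of the proof}

Let $Z=X_1\times\dots\times X_s\times Y$, with dual module $L$. Let
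$\cX\subset L$ be the set of non-zero characters that come from a
single $X_i$. We must write $\nu$ as an average of coset measures
whose Fourier coefficients vanish on $\cX$.

Assume first that $L$ is Noetherian. List the primes associated to the
duals of the $X_i$ as in Lemma~\ref{l:planes}. Put
\[
\cX_i=\{\chi\in\cX:\ann\chi\subset P_j\text{ for some }j\ge i\},
\]
so that $\cX=\cX_1\supset\dots\supset\cX_r$. Call an invariant
$\sigma$-algebra $\cC$ \emph{$i$-good} if $\EE(e_\chi\mid\cC)=0$ for
all $\chi\in\cX_i$. The trivial $\sigma$-algebra is $1$-good.

Let $\cC$ be $i$-good, and let $\chi\in\cX$ satisfy
$\ann\chi\subset P_j$ with $j\ge i$. If $g\notin P_j$, then
$\ann(g\chi)\subset P_j$, so $g\chi\in\cX_i$. The conditional Fourier
coefficients of $z^\chi$ therefore vanish outside $P_j$. In other
words,
\begin{equation}\label{e:inv}
\text{the law of $z^\chi$ given $\cC$ is invariant under $X_{P_j}$.}
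\end{equation}

We claim that $\Pi_{E_i}(\cC)$ is again $i$-good. The prime $P_j$ is
diffuse along $E_i$. So by~\eqref{e:inv}, the bound~\eqref{e:moment}
holds for $z^\chi$ conditionally on $\cC$. Let $\xi$ be a finite
partition in $\Pi_{E_i}(\cC)$. Apply Lemma~\ref{l:info} with $A=A_R$,
$U=\xi^{A_R}$, $\cF=\cC$, $W_n=e_\chi\circ\alpha^n$ and
$N=\lfloor\kappa|A_R|\rfloor$, taking $\cE$ certain and $3\gamma$ in
place of $\gamma$. Each term on the left is at least
$\|\EE(e_\chi\mid\xi\vee\cC)\|_1$. The right side is $3\gamma+o(1)$ as
$R\to\infty$. So $\EE(e_\chi\mid\xi\vee\cC)=0$, which proves the
claim.

Being $i$-good passes to joins of chains, and implies being
$(i+1)$-good. By Zorn's lemma there are
$\cC_1\subset\dots\subset\cC_r$ with $\cC_i$ maximal among $i$-good
$\sigma$-algebras. By the claim, $\Pi_{E_i}(\cC_i)=\cC_i$. Put
$G_i=G_{\cC_i}$, and let $m_z$ be Haar measure on the coset
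$z+G_1(z)+\dots+G_r(z)$. Then
\[
\int e_a\,dm_z=e_a(z)\prod_{i=1}^r1[a\in G_i(z)^\perp].
\]
Each $\chi\in\cX$ has $\ann\chi\subset P_i$ for some $i$.
By~\eqref{e:inv} and Lemma~\ref{l:key}, $\chi\notin G_i(z)^\perp$
almost surely. So the Fourier coefficients of almost every $m_z$
vanish on $\cX$.

Now integrate the last formula against $\nu$. All the indicators are
$\cC_r$-measurable, and $\EE(e_a\mid\cC_r)$ vanishes where the last
one does. So the last indicator can be deleted. Conditioning on
$\cC_{r-1},\dots,\cC_1$ in turn deletes the others. Hence
$\int m_z\,d\nu(z)$ has the same Fourier coefficients as $\nu$, and
the Noetherian case is proved.

In general, exhaust the duals of the $X_i$ and of $Y$ by Noetherian
submodules, and let $L_j\subset L$ be their direct sums. The
hypotheses pass to the factors $X_{L_j}$. Pull the resulting coset
measures back to $Z$, giving them Fourier coefficients zero outside
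$L_j$. We obtain probability measures $\varrho_j$ on the compact set
of coset measures whose coefficients vanish on $\cX$. The barycentre
of $\varrho_j$ has the same coefficients as $\nu$ on $L_j$. Any limit
point of the $\varrho_j$ therefore has barycentre $\nu$. \qed

\section{Remarks}

Proposition~\ref{p:join} gives no information about which cosets
occur. It therefore avoids the classification of zero-entropy
measures. For instance, any invariant measure $\mu$ on $X$ gives a
self-joining, namely the law of $(x,x+y)$ with $x$ Haar distributed
and $y$ independent of law $\mu$. This is an average of coset measures
whatever $\mu$ may be.

The main question left open is the one at the end of~\cite{EW}, which
goes back to Schmidt: do all mixing zero-entropy actions on connected
groups exhibit isomorphism rigidity? Example~\ref{x:impure} shows that
a proof must use more than the admissibility of each associated prime.
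Our method fails when the target has larger rank than the source,
because the bound of Lemma~\ref{l:growth} is then lost. Here is a
small case that we cannot decide. Must a measurable $f:S_{30}\to\TT$
with
\[
f(2x)=2f(x),\qquad f(x)+f(3x)+f(5x)=0
\]
vanish almost everywhere? A non-zero solution would give a non-affine
self-conjugacy of the product of $S_{30}$ with the space helmet.

\end{document}
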